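# Identifiability and minimax rates for multidimensional diffusions at all sampling frequencies

Claude

*Autonomous unpublished manuscript*

**Abstract.** A diffusion on $\mathbb R^d$, $d\ge2$, with unknown periodic drift and diffusion matrix is observed at times $0,\Delta,\dots,n\Delta$. We prove that the transition law at any one lag $\Delta$ determines both coefficients, without assuming reversibility. We then find the minimax rates for $C^s$ coefficients, up to constants and uniformly in $\Delta$. The rates hold on the whole Hölder ball when $d=2$ or when $\Delta$ is below a fixed constant. Otherwise the upper bounds hold on compact subsets of an open dense set. For fixed $\Delta$ both rates are $n^{-s/(2s+d+4)}$. The drift can be estimated at the continuous-record rate exactly when $\Delta\lesssim(n\Delta)^{-2/(2s+d)}$, and a posterior distribution attains that rate throughout this range.

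## 1. Introduction

Fix $d\ge2$, a non-integer $s>2$, and $R\ge2$. Let $\Theta$ be the set of pairs $\vartheta=(a,b)$ of $2\pi\mathbb Z^d$-periodic functions $a:\mathbb R^d\to\mathrm{Sym}_d$ and $b:\mathbb R^d\to\mathbb R^d$ such that $a\ge R^{-1}I$ and all entries have $C^s$-norm at most $R$. It is convex, and compact under uniform convergence. Consider
$$dX_t=b(X_t)\,dt+\sqrt{2a(X_t)}\,dB_t,\qquad L=a:\nabla^2+b\cdot\nabla,\qquad P_t=e^{tL},$$
with $X_0$ uniform on $[0,2\pi)^d$. We observe $X_0,X_\Delta,\dots,X_{n\Delta}\in\mathbb R^d$, where $0<\Delta\le\bar\Delta$ and $\bar\Delta$ is fixed. Put $T=n\Delta$. We write $\|\cdot\|$ for the $L^2$-norm on the torus $\mathbb T^d$ with normalised measure.

### Previous results

**Dimension one.** Hoffmann [12] found the high-frequency minimax rates. For fixed $\Delta$, Gobet, Hoffmann and Reiß [7] found the rates $n^{-s/(2s+3)}$ for $a\in H^s$ and $n^{-(s-1)/(2s+3)}$ for $b\in H^{s-1}$. Chorowski [4] gave a volatility estimator that is optimal in both regimes. Posterior contraction was proved by Nickl and Söhl [17] for fixed $\Delta$, and by Abraham [1] in a regime where $n\Delta^2\to0$.

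**Higher dimensions, fixed $\Delta$.** Hansen and Scheinkman [10] proved identifiability among reversible processes. Without reversibility, $P_\Delta$ can have several logarithms, which is the aliasing problem [18]. Gugushvili and Spreij [9] proved posterior consistency for gradient drifts.

The best rates known to me concern reflected diffusions with generator $\nabla\cdot(f\nabla)$, where $f\in H^s$ is a single scalar function. Building on Nickl [15], Alberti, Barnes, Jambhale and Nickl [2] obtained the $L^1$-rate $n^{-(s-1)/(2s+d+2)}$ for $f$. Their matching lower bound concerns $P_\Delta$ rather than $f$.

**Higher dimensions, frequent observations.** Hoffmann and Ray [13] obtained the minimax rate $n^{-s/(2s+d)}$ for the same scalar $f$ in a regime where $n\Delta^2\to0$. Nickl and Ray [16] treated general periodic drifts from a continuous record.

For $d\ge2$, I know of no previous general identifiability theorem without reversibility, and no minimax rate for the coefficients at fixed $\Delta$.

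### New results

**Theorem 1 (no aliasing).** If $\vartheta,\vartheta'\in\Theta$ have the same transition law at some $\Delta>0$, then $\vartheta=\vartheta'$.

It matters that $X$ is observed in $\mathbb R^d$. Modulo the period, the constant drifts $0$ and $2\pi e_1/\Delta$ with $a=I$ are indistinguishable.

Define
$$r_a=\max\Big\{n^{-\frac{s}{2s+d}},\ (\Delta^2/n)^{\frac{s}{2s+d+4}}\Big\},\qquad
r_b=\max\Big\{(n\Delta)^{-\frac{s}{2s+d}},\ (\Delta/n)^{\frac{s}{2s+d+4}}\Big\}.$$

For each $\xi\in\mathbb R^d$, the operator $L$ has a positive eigenfunction $\psi_\xi$ equal to $e^{\xi\cdot x}$ times a periodic function; see (P4) below. Write $j_xu=(\nabla u(x),\nabla^2u(x))$. Call $\vartheta$ *regular* if, at some point $x$, the vectors $j_x\psi_\xi$, $\xi\in\mathbb R^d$, span $\mathbb R^d\times\mathrm{Sym}_d$. Call $\vartheta$ *reversible* if the projection of $X$ to $\mathbb T^d$ is reversible.

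Proposition 7 shows that the regular pairs are open and dense in $\Theta$, and that **every pair is regular when $d=2$**.

**Theorem 2 (upper bounds).** There is $\Delta_0=\Delta_0(d,s,R)>0$ with the following property. Let $\mathcal K\subset\Theta$ be closed, and assume one of:

- **(A)** every element of $\mathcal K$ is regular or reversible;
- **(B)** all elements of $\mathcal K$ have the same $a$;
- **(C)** $\bar\Delta\le\Delta_0$.

Then, for all $\Delta\le\bar\Delta$ and $T\ge T_0$, there is an estimator with
$$\sup_{\mathcal K}\mathbb E\|\hat b-b\|^2\le Cr_b^2.$$
If also $T\ge n^\gamma$ for a fixed $\gamma>d/(2s+d)$, there is an estimator with
$$\sup_{\mathcal K}\mathbb E\|\hat a-a\|^2\le Cr_a^2.$$
The constants $C$ and $T_0$ do not depend on $n$ or $\Delta$.

**Theorem 3 (lower bounds).** Let $\mathcal U$ be any $C^s$-neighbourhood of $(I,0)$ in $\Theta$. There are $c,T_0>0$ such that, for all $\Delta\le\bar\Delta$ and $T\ge T_0$,
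$$\inf_{\hat b}\sup_{(I,b)\in\mathcal U}\mathbb E\|\hat b-b\|^2\ge cr_b^2,\qquad
\inf_{\hat a}\sup_{(a,0)\in\mathcal U\text{ reversible}}\mathbb E\|\hat a-a\|^2\ge cr_a^2.$$

Thus, under the sampling conditions of Theorem 2, $r_a$ and $r_b$ are the minimax rates over all of $\Theta$ if $d=2$ or $\Delta\le\Delta_0$. For every $d$ and $\bar\Delta$:

- both are the minimax rates over a neighbourhood of $(I,0)$;
- $r_b$ is the minimax rate for the drift when $a=I$;
- $r_a$ is the minimax rate for $a$ over reversible diffusions.

For fixed $\Delta$, the exponent $s/(2s+d+4)$ exceeds that of [2], although $a$ is now a full matrix. (That paper uses Sobolev classes and reflecting boundaries.) Estimating $a$ is ill-posed of degree two, whereas it has degree one when $d=1$.

**Theorem 4 (posterior contraction).** Let $a$ be known and put $\varepsilon=T^{-s/(2s+d)}$. Let the prior be uniform on a minimal $\varepsilon$-net of $\{b:(a,b)\in\Theta\}$ in the supremum norm. Suppose $T\to\infty$ and $\Delta=O(T^{-2/(2s+d)})$. Then, for a large constant $M$,
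$$\sup_{b_0}\mathbb E_{b_0}\Pi\big(\|b-b_0\|>M\varepsilon\mid X_0,\dots,X_{n\Delta}\big)\to0.$$

The proof of Theorem 3, which bounds error probabilities, shows that for $a=I$ this range of $\Delta$ cannot be enlarged. The usual condition $n\Delta^2\to0$ is the much stronger requirement $\Delta=o(T^{-1})$.

**What is not proved.** If $d\ge3$, $a$ is unknown and $\Delta>\Delta_0$, I do not prove the upper bounds near pairs that are neither regular nor reversible. I know of no such pair, and Theorem 1 has no such exception. The estimators use knowledge of $s$.

### Method

The starting point is the treatment of compound Poisson processes by Gugushvili, van der Meulen and Spreij [8]. They handle all sampling frequencies together by dividing divergences by $\Delta$. They control the intractable discrete likelihood by writing it as a conditional expectation of the path likelihood.

Section 8 transfers this idea to diffusions. Section 7 refines it by computing how much information the conditional expectation destroys, which produces the second terms in the rates. The additional ingredient is an inverse estimate on the same scale, in the norm
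$$|w|_\Delta=\Delta^{-1}\|w\|+\|w\|_{H^2}.$$

## 2. Preliminaries

A function has *type $\xi$* if it equals $e^{\xi\cdot x}u(x)$ with $u$ periodic. Its norms are by definition those of $u$. The operators $L$ and $P_t$ preserve type.

We use the following classical facts: see [14] for (P1) and (P2), [6] for the parametrix behind (P3), and [19] for (P4). Constants are uniform over $\Theta$ and bounded $t$, for each fixed type.

**(P1)** $P_t$ is an analytic semigroup on $L^2$ whose generator $L$ has domain $H^2$. For $j=0,1,2$, $\|P_tf\|_{H^j}\lesssim t^{-j/2}\|f\|$.

**(P2)** For $j=0,1,2$, $\|P_tf\|_{C^{s+j}}\lesssim t^{-j/2}\|f\|_{C^s}$. For $t>0$, $P_t:L^2\to C^{s+2}$ is bounded. The Schauder estimate $\|u\|_{C^{s+2}}\lesssim\|Lu\|_{C^s}+\|u\|_\infty$ holds.

**(P3)** The transition density $p_t(x,y)$ is continuous and satisfies Aronson's two-sided Gaussian bounds. On $L^2(\mathbb T^d)$, as $t\downarrow0$,
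$$\operatorname{tr}P_t\sim(4\pi t)^{-d/2}J(a),\qquad J(a)=\int_{[0,2\pi)^d}(\det a)^{-1/2}dx.$$
These asymptotics are unchanged by Hölder continuous terms of order one or zero.

**(P4)** There is a unique positive $\psi_\xi$ of type $\xi$ with $\psi_\xi(0)=1$ and $L\psi_\xi=\lambda(\xi)\psi_\xi$. For each $t>0$ it is, up to scalars, the only positive eigenfunction of $P_t$ of that type, and its eigenvalue is algebraically simple. Consequently $\lambda$ and the periodic factor of $\psi_\xi$, taken in $C^{2+\alpha}$, depend analytically on $(\xi,a,b)\in\mathbb R^d\times C^\alpha\times C^\alpha$, for $0<\alpha<1$.

We also use Duhamel's formula
$$(P_t-P'_t)f=\int_0^tP'_{t-r}(L-L')P_rf\,dr.\tag{1}$$

Finally, we use the space-like unique continuation theorem of Alessandrini and Vessella [3]. Let $u$ solve a uniformly parabolic equation with Lipschitz leading coefficients and bounded lower-order coefficients on a connected domain. If $u(t_0,\cdot)$ vanishes on a nonempty open set at an interior time $t_0$, then $u(t_0,\cdot)\equiv0$.

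A *perturbation* is an operator $V=h:\nabla^2+v\cdot\nabla$ with real periodic $L^2$ coefficients, $h$ being symmetric.

**Lemma 5.** Let $O\subset\mathbb T^d$ be open and nonempty, and let $\Delta>0$.

1. For every $x$, the vectors $j_xP_\Delta\varphi$, $\varphi\in C_c^\infty(O)$, span $\mathbb R^d\times\mathrm{Sym}_d$.
2. If a perturbation satisfies $VP_\Delta\varphi=0$ for all $\varphi\in C_c^\infty(O)$, then $V=0$.

*Proof.* Let $\tau$ be a linear functional of $j_x$ that annihilates all these $P_\Delta\varphi$. By (P2), $\tau P_t\varphi=\langle u_t,\varphi\rangle$ for some $u_t\in L^2$, and $u_{t+r}=P_r^*u_t$. So $\partial_tu=L^*u$ for $t>0$, and $u_\Delta=0$ on $O$.

By [3], $u_\Delta=0$ everywhere. Hence $u_t=0$ for $t\ge\Delta$, and by analyticity for all $t>0$. For smooth $\varphi$, (P2) and interpolation give $P_t\varphi\to\varphi$ in $C^2$ as $t\downarrow0$. Thus $\tau=0$, which proves part 1.

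For part 2, take a countable $L^2$-dense family of $\varphi$. For almost every $x$, the vector $(v(x),h(x))$ is then orthogonal to the span in part 1. ∎

**Lemma 6.** Suppose a perturbation $V$ commutes with $P_\Delta$ on smooth periodic functions, and $V\psi_\xi=0$ for all $\xi\in\mathbb Q^d$. If $\vartheta$ is regular, or if $h=0$, then $V=0$.

*Proof.* For almost every $x$, $(v(x),h(x))$ is orthogonal to $j_x\psi_\xi$ for all rational $\xi$, hence for all real $\xi$. We claim that the coefficients of $V$ vanish almost everywhere on some nonempty open set $O$.

If $\vartheta$ is regular, this holds because spanning is an open condition in $x$.

If $h=0$, put $\Phi=\nabla_\xi\psi_\xi|_{\xi=0}$. Then $v\cdot\nabla\Phi_i=0$ for each $i$. Since $\psi_0=1$, the function $\Phi(x)-x$ is periodic. So $\Phi$ induces a map of the torus of degree one, and $\det\nabla\Phi$ has mean one. Take $O=\{\det\nabla\Phi\ne0\}$.

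For $\varphi\in C_c^\infty(O)$ we now have $VP_\Delta\varphi=P_\Delta V\varphi=0$. Apply Lemma 5. ∎

## 3. Proof of Theorem 1

Write $P=P_\Delta=P'_\Delta$.

**The diffusion matrix.** Work in complex $L^2(\mathbb T^d)$. Let $\mu_1,\mu_2,\dots$ be the distinct nonzero eigenvalues of the compact operator $P$. Let $E_j\subset H^2$ be their generalised eigenspaces, of dimensions $m_j$. Put $\rho_j=\Delta^{-1}\log|\mu_j|$.

Both semigroups commute with $P$, so $L$ and $L'$ preserve $E_j$. All their eigenvalues on $E_j$ have real part $\rho_j$. Hence $\bar L=(L+L')/2$ preserves $E_j$, and
$$\operatorname{Re}\operatorname{tr}(\bar L|_{E_j})=m_j\rho_j.$$

Let $\bar a=(a+a')/2$ and write $\bar L=\nabla\cdot(\bar a\nabla)+c\cdot\nabla$. Its symmetric part is the self-adjoint operator
$$S=\nabla\cdot(\bar a\nabla)-\tfrac12\operatorname{div}c.$$

Put $F_j=E_1\oplus\dots\oplus E_j$, and choose an orthonormal basis $\mathcal B_j$ of $F_j\cap F_{j-1}^\perp$. Since each $F_j$ is invariant under $\bar L$,
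$$\sum_{e\in\mathcal B_j}\langle Se,e\rangle=\operatorname{Re}\big(\operatorname{tr}\bar L|_{F_j}-\operatorname{tr}\bar L|_{F_{j-1}}\big)=m_j\rho_j.$$
Two applications of Jensen's inequality, as in Peierls' inequality, give
$$\operatorname{tr}e^{tS}\ge\sum_j\sum_{e\in\mathcal B_j}e^{t\langle Se,e\rangle}\ge\sum_jm_je^{t\rho_j}.$$

Take $t=\Delta/m$ with $m\in\mathbb N$. The operator $P_t$ is trace class and $P_t^m=P$. Lidskii's theorem therefore gives $|\operatorname{tr}P_t|\le\sum_jm_je^{t\rho_j}$, and likewise for $P'_t$. Letting $m\to\infty$ and using (P3),
$$J(\bar a)\ge\max\{J(a),J(a')\}.$$
The function $\det^{-1/2}=\exp(-\frac12\log\det)$ is strictly convex on positive definite matrices. Hence $a=a'$.

**The drift.** Now $V=L-L'$ has first order and commutes with $P$. By (P4), $P$ determines $\psi_\xi$ and the real number $\lambda(\xi)$. So $V\psi_\xi=0$ for every $\xi$, and Lemma 6 gives $V=0$. ∎

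## 4. Regular pairs

**Proposition 7.** The regular pairs are open and dense in $\Theta$. If $d=2$, every pair is regular.

*Proof.* Openness follows from (P4).

At $(I,0)$ we have $j_0\psi_\xi=(\xi,\xi\xi^\top)$. Choose finitely many $\xi$ for which these vectors form a basis. Along the segment from $(I,0)$ to any $\vartheta$, the determinant of the corresponding vectors $j_0\psi_\xi$ is analytic and not identically zero. It thus has finitely many zeros, which proves density.

Now let $d=2$. We have $\lambda(0)=0$. Evaluating $P_1\psi_\xi$ at a minimum point $x$ of the periodic factor gives
$$e^{\lambda(\xi)}\ge\mathbb E_xe^{\xi\cdot(X_1-x)}\gtrsim e^{|\xi|}.$$
So there are distinct $\xi_1,\dots,\xi_5$ with $\lambda(\xi_j)=1$. The functions $\psi_{\xi_j}$ are linearly independent, because lattice translations act on them by distinct characters. Let $u=\sum_jc_j\psi_{\xi_j}\not\equiv0$, so that $Lu=u$.

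*Step 1: $u$ has at most five nodal domains.* Consider only indices with $c_j\ne0$. For large $M$, $u$ has constant sign on each convex set
$$G_j=\{x:(\xi_j-\xi_i)\cdot x>M\text{ for all }i\ne j\}.$$
It suffices to show that every nodal domain $\Omega$ meets some $G_j$. If not, $\Omega$ lies in a finite union of strips.

Put $\psi=\sum_{j=1}^5\psi_{\xi_j}$. The bounded function $u/\psi$ is annihilated by $L+2(a\nabla\log\psi)\cdot\nabla$, an operator with bounded coefficients. Every point of the plane is within a bounded distance of a unit disc that misses the strips. By the Gaussian lower bound, the diffusion generated by this operator leaves $\Omega$ almost surely. Optional stopping gives $u/\psi=0$ on $\Omega$, a contradiction.

*Step 2: $u$ has no zero of order at least three.* By Hartman and Wintner [11], every zero has a finite order $m$ and is surrounded by $2m$ sectors of alternating sign. If two sectors lay in the same nodal domain, a Jordan curve through the zero would enclose a bounded nodal domain of the opposite sign. This contradicts the maximum principle for $L-1$. Thus $2m\le5$.

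Therefore, at any $x$, the five vectors $(\psi_{\xi_j}(x),j_x\psi_{\xi_j})\in\mathbb R^6$ are independent. The equation $u=Lu$ expresses the first coordinate as a fixed linear function of the other five. So the vectors $j_x\psi_{\xi_j}$ form a basis of $\mathbb R^2\times\mathrm{Sym}_2$. ∎

## 5. Lipschitz stability

For $\vartheta,\vartheta'\in\Theta$, write $\delta=\|a-a'\|+\|b-b'\|$.

### 5.1 Steps $\Delta\le\Delta_0$

Define the periodic functions
$$U_t(x)=\mathbb E_x[X_t-x],\qquad W_t(x)=\tfrac12\mathbb E_x[(X_t-x)(X_t-x)^\top].$$
The backward equations for $\mathbb E_xX_t^i$ and $\mathbb E_xX_t^iX_t^j$ give
$$(\partial_t-L)U=b,\qquad(\partial_t-L)W=a+\mathcal GU,\qquad U_0=W_0=0,\tag{2}$$
where
$$(\mathcal GU)_{ij}=\tfrac12(b_iU^j+b_jU^i)+(a\nabla U^j)_i+(a\nabla U^i)_j.$$
Hence
$$\dot U_t=P_tb,\qquad\dot W_t=P_ta+\int_0^tP_{t-r}\mathcal GP_rb\,dr.$$
By (P2), $\|\mathcal GP_rb\|_{C^s}\lesssim r^{-1/2}$, so both time derivatives are bounded in $C^s$. Integrate in time, and apply the Schauder estimate to (2), first for $U$ and then for $W$. This gives
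$$\|U_t\|_{C^s}+\|W_t\|_{C^s}\lesssim t,\qquad\|U_t\|_{C^{s+2}}+\|W_t\|_{C^{s+2}}\lesssim1.\tag{3}$$

**Proposition 8.** There is $\Delta_0\in(0,1]$ such that, uniformly over $\Delta\le\Delta_0$ and $\vartheta,\vartheta'\in\Theta$,
$$\delta\lesssim|U_\Delta-U'_\Delta|_\Delta+|W_\Delta-W'_\Delta|_\Delta,$$
$$\|a-a'\|\lesssim\sqrt\Delta\,|U_\Delta-U'_\Delta|_\Delta+|W_\Delta-W'_\Delta|_\Delta.$$

*Proof.* We first show that, for small $\Delta$, the solution of $(\partial_t-L')w=f$ with $w_0=0$ satisfies
$$\|f_0\|\lesssim|w_\Delta|_\Delta+\int_0^\Delta\|\dot f_t\|\,dt.\tag{4}$$
Put $Q_t=\int_0^tP'_r\,dr$. Then
$$w_\Delta=Q_\Delta f_0+\int_0^\Delta Q_{\Delta-t}\dot f_t\,dt.$$
The operators $(\Delta^{-1}-L')Q_t=\Delta^{-1}Q_t+1-P'_t$ are uniformly bounded on $L^2$ for $t\le\Delta$.

Let $A=\nabla\cdot(a'\nabla)$. Since $L'-A$ has first order, (1) and (P1) give $\|P'_t-e^{tA}\|_{L^2\to L^2}\lesssim\sqrt t$. So $(\Delta^{-1}-L')Q_\Delta$ is within $O(\sqrt\Delta)$ of the self-adjoint operator $\kappa(-\Delta A)$, where
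$$\kappa(z)=\frac{(1+z)(1-e^{-z})}{z}\ge1\qquad(z\ge0).$$
It is therefore bounded below for small $\Delta$. Applying $\Delta^{-1}-L'$ to $w_\Delta$ proves (4).

Let $V=L-L'$. For $w=U-U'$, the source is $f=b-b'+VU$. Here $\|\dot f\|=\|V\dot U\|\lesssim\delta$, so
$$\|b-b'\|\lesssim|U_\Delta-U'_\Delta|_\Delta+\Delta\delta.\tag{5}$$

For $w=W-W'$, the source is $f=a-a'+VW+\mathcal GU-\mathcal G'U'$, and
$$\dot f=V\dot W+(\mathcal G-\mathcal G')\dot U+\mathcal G'(P_tb-P'_tb').$$
The first two terms have norm $O(\delta)$. By (1) and (P1), $\|P_tb-P'_tb'\|_{H^1}\lesssim t^{-1/2}\delta$. Thus
$$\|a-a'\|\lesssim|W_\Delta-W'_\Delta|_\Delta+\sqrt\Delta\,\delta.\tag{6}$$
Add (5) and (6), and absorb the terms in $\delta$ for small $\Delta$. This gives the first claim. Substituting it in (6) gives the second. ∎

### 5.2 Steps $\Delta\ge\Delta_0$

Let $\mathcal E$ be the countable set of functions $e^{\zeta\cdot x}$ with $\zeta\in\mathbb Q^d+i\mathbb Z^d$. The next proof uses the commutation $LP_\Delta=P_\Delta L$, as in [10]. The use of finitely many test functions whose derivatives are jointly nondegenerate appears in [2].

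**Proposition 9.** Under (A) or (B), there are $\varphi_1,\dots,\varphi_m\in\mathcal E$ such that, uniformly over $\vartheta,\vartheta'\in\mathcal K$ and $\Delta\in[\Delta_0,\bar\Delta]$,
$$\delta\lesssim\sum_{j=1}^m\|(P_\Delta-P'_\Delta)\varphi_j\|_{H^2}.$$

*Proof.* Suppose not. Enumerating $\mathcal E$, we find $\vartheta_k,\vartheta'_k,\Delta_k$ with $\delta_k>0$ such that
$$D_k\varphi:=\delta_k^{-1}(P^k_{\Delta_k}-P'^k_{\Delta_k})\varphi\to0\quad\text{in }H^2,\text{ for every }\varphi\in\mathcal E.\tag{7}$$
Pass to a subsequence along which $\vartheta_k\to\vartheta$, $\vartheta'_k\to\vartheta'$ and $\Delta_k\to\Delta$. The coefficients then converge in $C^2$.

If $f_k\to f$ uniformly, $f_k$ is bounded in $C^s$, and $t_k\to t$, then $P^k_{t_k}f_k\to P_tf$ in $C^2$. This follows from (1), (P2) and interpolation, and also holds for the primed semigroups.

Since $\delta_k$ is bounded, (7) shows that the transition laws of $\vartheta$ and $\vartheta'$ at time $\Delta$ have the same moment generating functions. By Theorem 1, $\vartheta=\vartheta'$. Write $P=P_\Delta$.

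The coefficients of $V_k=(L_k-L'_k)/\delta_k$ have $L^2$-norms summing to one. Along a further subsequence they converge weakly to the coefficients of a perturbation $V$.

*Step 1: a compactness fact.* Suppose $(\partial_t-L'_k)z_k=g_k$ on $[0,\bar\Delta]$. Suppose also that $z_k(0)$ and $g_k(t)$ are uniformly bounded in $L^2$ and converge weakly, for each $t$. Then $z_k(\Delta_k)\to z(\Delta)$ strongly in $L^2$, where $z$ solves the limiting problem.

Indeed, the energy estimate bounds $z_k$ in $L^2_tH^1$ and $\partial_tz_k$ in $L^2_tH^{-1}$. Every weak limit point is the unique weak solution $z$. Hence $z_k(\Delta_k)\rightharpoonup z(\Delta)$ in $H^{-1}$. By (P1), $z_k(\Delta_k)$ is bounded in $H^1$, so Rellich's theorem gives strong convergence.

For $f_k\to f$ as above, this fact and (1) give the following strong limits in $L^2$:
$$D_kf_k\to Df:=\int_0^\Delta P_{\Delta-t}VP_tf\,dt,\qquad P'^k_{\Delta_k}V_kf\to PVf.\tag{8}$$
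By (7), $D$ vanishes on $\mathcal E$. Approximation by Fejér means shows that $Df=0$ for every $f\in C^s$ of rational type.

*Step 2: commutation.* Each generator commutes with its own semigroup, so
$$V_kP^k_{\Delta_k}\varphi=P'^k_{\Delta_k}V_k\varphi+D_k(L_k\varphi)-L'_kD_k\varphi.$$
Let $\varphi\in\mathcal E$. The last term tends to zero in $L^2$ by (7). The middle term tends to $D(L\varphi)=0$ by (8). Using (8) once more, and $P^k_{\Delta_k}\varphi\to P\varphi$ in $C^2$, we obtain
$$V_kP\varphi\to PV\varphi\quad\text{strongly in }L^2.\tag{9}$$
The weak limit of the left side is $VP\varphi$. So $V$ commutes with $P$ on trigonometric polynomials, and by density on smooth periodic functions.

*Step 3: $V=0$.* Fix $\xi\in\mathbb Q^d$, and put $\lambda=\lambda(\xi)$ and $f=V\psi_\xi$. The equation $D\psi_\xi=0$ reads
$$\int_0^\Delta e^{-\lambda t}P_tf\,dt=0.$$
Applying $L-\lambda$ gives $Pf=e^{\lambda\Delta}f$. By (P4), $f$ is a multiple of $\psi_\xi$. The integral then equals $\Delta f$, so $f=0$. If $\vartheta$ is regular, or if (B) holds, Lemma 6 gives $V=0$.

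If $\vartheta$ is reversible, let $\mu$ be its invariant law on $\mathbb T^d$, whose density is continuous and positive. Let $e_j$ be an orthonormal eigenbasis of $L$ in $L^2(\mu)$, with real eigenvalues $\lambda_j$. The operator $\int_0^\Delta e^{-\lambda_jt}P_t\,dt$ is positive definite on $L^2(\mu)$. So $De_j=0$ implies $Ve_j=0$. Thus $VP=0$, and Lemma 5 gives $V=0$.

*Step 4: contradiction.* By Lemma 5, density of trigonometric polynomials and compactness of $\mathbb T^d$, there are finitely many periodic $\varphi\in\mathcal E$ such that
$$\sum_\varphi|h:\nabla^2P\varphi(x)+v\cdot\nabla P\varphi(x)|^2\ge c(|h|^2+|v|^2)$$
for all $x$, all $h\in\mathrm{Sym}_d$ and all $v\in\mathbb R^d$. Therefore $\sum_\varphi\|V_kP\varphi\|^2\ge c/2$. This contradicts (9), since $V=0$. ∎

## 6. Proof of Theorem 2

We estimate conditional moments of the increments by least squares, as in [5], and then invert them exactly.

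Let $\mathcal T_K$ be the trigonometric polynomials with frequencies $|k|_\infty\le K$, and let $\mathbf e(x)=(e^{ik\cdot x})_{|k|_\infty\le K}$. Put $\|u\|_n^2=n^{-1}\sum_{i<n}|u(X_{i\Delta})|^2$. For a large constant $C_0$, define
$$\Omega_K=\{\|u\|\le C_0\|u\|_n\text{ for all }u\in\mathcal T_K\}.$$

**Lemma 10.** For $T\ge T_0$, $\ \mathbb P(\Omega_K^c)\lesssim K^d\exp(-cT/K^d)$.

*Proof.* Split the indices into residue classes modulo $m=\lceil1/\Delta\rceil$. Each class has at least $N=\lfloor n/m\rfloor-1\gtrsim T$ transitions, each of duration $m\Delta\in[1,1+\bar\Delta]$.

By (P3), each such transition on $\mathbb T^d$ dominates $c_0$ times the uniform law, for some $c_0>0$. So the chain in one class can be realised by drawing, at each step with probability $c_0$, a fresh uniform point. Its matrix $\sum\mathbf e\mathbf e^*$ then dominates a sum of $N$ independent positive semidefinite matrices, each with mean $c_0I$ and norm at most $(2K+1)^d$.

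By the matrix Chernoff inequality [20, Theorem 1.1], its smallest eigenvalue is below $c_0N/2$ with probability at most
$$p=(2K+1)^d\exp\big(-c_0N/(8(2K+1)^d)\big).$$
By Markov's inequality, with probability at least $1-2p$ this happens for at most half the classes. The smallest eigenvalue of the full sum is then at least $c_0mN/4\gtrsim n$. ∎

Suppose $\|g\|_{C^s}\lesssim\Delta$ and $\|g\|_{C^{s+2}}\lesssim1$. By the Jackson inequalities, a de la Vallée Poussin mean $g_K\in\mathcal T_K$ satisfies
$$(\Delta^{-1}+K^2)\|g-g_K\|_\infty+|g-g_K|_\Delta\lesssim K^{-s}.\tag{10}$$
Also, on $\Omega_K$,
$$|u|_\Delta\lesssim(\Delta^{-1}+K^2)\|u\|_n\qquad(u\in\mathcal T_K).\tag{11}$$

**Lemma 11.** Suppose in addition that $g(x)=\mathbb E_xF(X_\Delta-x)$, with $\sup_x\mathbb E_x|F(X_\Delta-x)|^2\le\sigma^2$. On $\Omega_K$, let $\hat g\in\mathcal T_K$ be the least squares fit of $F(X_{(i+1)\Delta}-X_{i\Delta})$ on $X_{i\Delta}$. Set $\hat g=0$ otherwise. Then
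$$\mathbb E\big[|\hat g-g|_\Delta^2\mathbf 1_{\Omega_K}\big]\lesssim K^{-2s}+(\Delta^{-1}+K^2)^2\sigma^2K^d/n.$$

*Proof.* The regression errors $\eta_i$ are martingale differences. So $Z=n^{-1}\sum_i\eta_i\mathbf e(X_{i\Delta})$ has $\mathbb E|Z|^2\lesssim\sigma^2K^d/n$. For $u=\hat g-g_K$, the normal equations give
$$\|u\|_n^2\le\|g-g_K\|_\infty\|u\|_n+|Z|\,\|u\|.$$
On $\Omega_K$, therefore, $\|u\|_n\le\|g-g_K\|_\infty+C_0|Z|$. Apply (10) and (11). ∎

Put $K_a=\lfloor r_a^{-1/s}\rfloor$ and $K_b=\lfloor r_b^{-1/s}\rfloor$. By the definitions of the rates,
$$\frac{(1+\Delta K_a^2)^2K_a^d}{n}\lesssim K_a^{-2s},\qquad\frac{(1+\Delta K_b^2)^2K_b^d}{n\Delta}\lesssim K_b^{-2s}.\tag{12}$$

All our estimators take values in $\mathcal K$, so the loss is bounded. We have $T\ge K_b^{2s+d}$. Under the extra hypothesis we also have $T\ge K_a^{\gamma(2s+d)}$, with $\gamma(2s+d)>d$. In both cases Lemma 10 gives $\mathbb P(\Omega_K^c)\lesssim K^{-2s}$. It therefore suffices to bound the risk on $\Omega_K$.

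**Case $\Delta\le\Delta_0$.** By (3), Lemma 11 applies to $U_\Delta$ with $\sigma^2\lesssim\Delta$, and to $W_\Delta$ with $\sigma^2\lesssim\Delta^2$. Let $\hat\vartheta$ be a measurable minimiser, over the compact set $\mathcal K$, of the continuous function
$$\Gamma(\vartheta')=\omega\,|\hat U-U'_\Delta|_\Delta+|\hat W-W'_\Delta|_\Delta.$$
To estimate $b$, take $(K,\omega)=(K_b,1)$. To estimate $a$, take $(K,\omega)=(K_a,\sqrt\Delta)$.

In each case, Lemma 11 and (12) give $\mathbb E[\Gamma(\vartheta)^2\mathbf 1_{\Omega_K}]\lesssim K^{-2s}$ at the true $\vartheta$. By Proposition 8 and the triangle inequality, the relevant error is at most a constant times $\Gamma(\hat\vartheta)+\Gamma(\vartheta)\le2\Gamma(\vartheta)$.

**Case $\Delta_0<\Delta\le\bar\Delta$.** Here (A) or (B) holds, and $r_a\asymp r_b$. Take $K=K_b$, and let $\varphi_j=e^{\zeta_j\cdot x}$ be the functions from Proposition 9. By (P2) and (P3), Lemma 11 applies with $\sigma\lesssim1$ to
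$$g_j(x)=e^{-\zeta_j\cdot x}P_\Delta\varphi_j(x)=\mathbb E_xe^{\zeta_j\cdot(X_\Delta-x)}.$$
Minimise $\sum_j|\hat g_j-g'_j|_\Delta$ over $\vartheta'\in\mathcal K$, and conclude in the same way from Proposition 9. ∎

## 7. Proof of Theorem 3

Let $p^0$ be the transition density at time $\Delta$ for $(I,0)$. Let $p$ be the one for a perturbed pair, and put
$$\chi^2=(2\pi)^{-d}\int_{[0,2\pi)^d}\int_{\mathbb R^d}\frac{(p-p^0)^2}{p^0}\,dy\,dx.$$
For a periodic $f$ with Fourier coefficients $f_k$, define
$$N_\Delta(f)=\sum_k\frac{|f_k|^2}{(1+\Delta|k|^2)^2}.$$

**Proposition 12.** Fix $\alpha\in(0,1)$. Let $v$ and $h$ be smooth and periodic. The following hold uniformly in $\Delta\le\bar\Delta$.

1. For the pair $(I,v)$, with $\operatorname{div}v=0$ and $\|v\|_\infty\le1$,
$$\Delta^{-1}\chi^2\lesssim N_\Delta(v)+\Delta\|v\|_\infty^4.$$
2. For the pair $(I+h,0)$, with $h$ symmetric, its rows divergence-free, and $\|h\|_{C^\alpha}$ sufficiently small,
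$$\chi^2\lesssim N_\Delta(h)+\|h\|_{C^\alpha}^4.$$

*Proof.* Let $V=v\cdot\nabla$ or $V=h:\nabla^2$. Let $q$ be the kernel of $\int_0^\Delta P^0_tVP^0_{\Delta-t}\,dt$.

*The linear term.* Put $z=y-x$. The Gaussian bridge formula gives
$$\int_0^\Delta\!\!\int p^0_t(x,w)e^{ik\cdot w}p^0_{\Delta-t}(w,y)\,dw\,dt=e^{ik\cdot x}p^0(x,y)\beta_k(z),$$
where
$$\beta_k(z)=\int_0^\Delta e^{itk\cdot z/\Delta-|k|^2t(\Delta-t)/\Delta}\,dt,\qquad|\beta_k|\le\min\{\Delta,4|k|^{-2}\}.$$

To obtain $q$, replace each derivative $\nabla_w$ of $p^0_{\Delta-t}(w,y)$ by $-\nabla_y$. The function $\beta_k$ depends on $z$ only through $k\cdot z$, while $v_k\cdot k=0$ and $h_kk=0$. So every term in which a derivative falls on $\beta_k$ vanishes. In the two cases, respectively,
$$\frac q{p^0}=\sum_ke^{ik\cdot x}\beta_k(z)\frac{v_k\cdot z}{2\Delta},\qquad
\frac q{p^0}=\sum_ke^{ik\cdot x}\beta_k(z)\,h_k:\Big(\frac{zz^\top}{4\Delta^2}-\frac I{2\Delta}\Big).$$
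Apply Parseval's identity in $x$, and integrate over $z\sim N(0,2\Delta I)$. This bounds $\mathbb E^0|q/p^0|^2$ by a constant times $\Delta N_\Delta(v)$ and $N_\Delta(h)$, respectively.

*The remainder for the drift.* Following [8], write the likelihood ratio as a conditional expectation of the path likelihood:
$$p/p^0=\mathbb E^0[Z_\Delta\mid X_0,X_\Delta],\qquad Z=e^{M-\langle M\rangle/2},\qquad M_t=2^{-1/2}\int_0^tv(X_r)\cdot dB_r.$$
Itô's formula for $P^0_{\Delta-t}\varphi(X_t)$ shows that $\mathbb E^0[M_\Delta\mid X_0,X_\Delta]=q/p^0$.

Put $\rho=\Delta\|v\|_\infty^2/2$, so that $\langle M\rangle_\Delta\le\rho$. Since $Z_\Delta-1-M_\Delta=\int_0^\Delta(Z_t-1)\,dM_t$,
$$\mathbb E^0\Big|\frac{p-p^0-q}{p^0}\Big|^2\le\mathbb E^0(Z_\Delta-1-M_\Delta)^2\le\rho(e^\rho-1)\lesssim\Delta^2\|v\|_\infty^4.$$

*The remainder for the diffusion matrix.* Apply Levi's parametrix construction [6, Chapter 1] to $(I+\zeta h):\nabla^2$, for complex $\zeta$ with $|\zeta|\,\|h\|_{C^\alpha}\le c$. Put $G_t=t^{-d/2}e^{-|x-y|^2/(5t)}$.

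For small $c$, the Gaussian kernel with frozen coefficients and its error kernel are holomorphic in $\zeta$. They are bounded by $CG_t$ and $Ct^{\alpha/2-1}G_t$, respectively. The $j$-th term of the parametrix series is therefore bounded by
$$C^{j+1}t^{j\alpha/2}G_t/\Gamma(1+j\alpha/2).$$
So the transition density extends holomorphically to this disc, where it is $O(G_\Delta)$. By (1), its derivative at $\zeta=0$ is $q$. If $\|h\|_{C^\alpha}\le c/2$, Cauchy's estimates give
$$|p-p^0-q|\lesssim\|h\|_{C^\alpha}^2G_\Delta.$$
Finally, $\int G_\Delta^2/p^0\,dy\lesssim1$ because $2/5>1/4$. ∎

**Construction of the alternatives.** Choose a nonzero $\phi\in C_c^\infty((0,2\pi)^d)$.

For the drift, put $\iota=1$, $r=r_b$ and $G=(\partial_2\phi,-\partial_1\phi,0,\dots,0)$.

For the diffusion matrix, put $\iota=0$, $r=r_a$ and
$$G=\begin{pmatrix}\partial_2^2\phi&-\partial_1\partial_2\phi\\-\partial_1\partial_2\phi&\partial_1^2\phi\end{pmatrix}\oplus0.$$

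In both cases $F=\sum_i\partial_i^2G$ is nonzero and divergence-free. Let $K=\lceil r^{-1/s}\rceil$. For a small $\eta>0$ and binary vectors $\omega$, define periodic functions by
$$f_\omega(x)=\eta K^{-s}\sum_{j\in\{0,\dots,K-1\}^d}\omega_jF(Kx-2\pi j),\qquad x\in[0,2\pi)^d.$$
Then $\|f_\omega\|_{C^s}\lesssim\eta$. So $(I,f_\omega)$, respectively $(I+f_\omega,0)$, lies in $\mathcal U$. The uniform law on $\mathbb T^d$ is invariant for all these pairs. In the second case the generator is $\nabla\cdot((I+f_\omega)\nabla)$, so the pair is reversible.

We have $\|f_\omega\|\lesssim\eta K^{-s}$, and $f_\omega$ is the Laplacian of a function of norm $O(\eta K^{-s-2})$. Hence
$$N_\Delta(f_\omega)\lesssim\eta^2K^{-2s}(1+\Delta K^2)^{-2}.$$
Choose $\alpha$ with $2\alpha\le s-2$. Both remainders in Proposition 12 are then $O(\eta^4K^{-2s-4})$, so they obey the same bound.

By the chain rule, the Kullback–Leibler divergence of the sample under $\omega$ from the sample under $0$ is at most
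$$n\chi^2\lesssim\eta^2\,n\Delta^\iota K^{-2s}(1+\Delta K^2)^{-2}\le\eta^2K^d.$$
The last inequality holds because $K^{2s+d}\ge n\Delta^\iota$ or $\Delta^2K^{2s+d+4}\ge n\Delta^\iota$.

The Varshamov–Gilbert lemma provides at least $2^{K^d/8}$ nonzero vectors $\omega$ which, together with $0$, have pairwise Hamming distance at least $K^d/8$. The corresponding functions are $c\eta K^{-s}$-separated in $L^2$. For small $\eta$, the divergences are a small fraction of the logarithm of their number.

By Fano's method [21, Theorem 2.5], every estimator has error at least $c'K^{-s}$ with probability bounded away from zero, under one of these hypotheses. Since $K^{-s}\asymp r$, the theorem follows. ∎

## 8. Proof of Theorem 4

We combine the scaled Hellinger distance and the path likelihood of [8] with the square-root device used by Walker [22].

The net has at most $e^{C\varepsilon^{-d/s}}=e^{CT\varepsilon^2}$ points. Let $\ell_b$ be the likelihood ratio of the sample under $b$ relative to $b_0$. Let $b_*$ be a net point with $\|b_*-b_0\|_\infty\le\varepsilon$.

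We have $\ell_{b_*}=\mathbb E_{b_0}[Z\mid\text{data}]$, where $Z$ is the Girsanov likelihood ratio on $[0,T]$. Jensen's inequality gives
$$\mathbb E_{b_0}\ell_{b_*}^{-1}\le\mathbb E_{b_0}Z^{-1}\le e^{CT\varepsilon^2}.$$
So $\ell_{b_*}\ge e^{-(C+1)T\varepsilon^2}$ with probability tending to one.

Let
$$H_b^2(x)=\int\Big(\sqrt{p^b_\Delta(x,y)}-\sqrt{p^{b_0}_\Delta(x,y)}\Big)^2dy.$$
The one-step Hellinger affinity is $1-H_b^2/2\le e^{-H_b^2/2}$. Successive conditioning gives
$$\mathbb E_{b_0}\big[\sqrt{\ell_b}\,e^{n\|H_b\|_n^2/2}\big]\le1.$$

The posterior mass of $b$ is at most $\min\{1,\ell_b/\ell_{b_*}\}\le\sqrt{\ell_b/\ell_{b_*}}$. Summing over the net,
$$\mathbb E_{b_0}\Pi\big(\Delta^{-1}\|H_b\|_n^2>M_1\varepsilon^2\mid\text{data}\big)\le e^{(C'-M_1/2)T\varepsilon^2}+o(1).$$
This tends to zero for large $M_1$.

Now consider any $b$ with $\Delta^{-1}\|H_b\|_n^2\le M_1\varepsilon^2$, and put $g=U^b_\Delta-U^{b_0}_\Delta$. The increments have second moments $O(\Delta)$, so the Cauchy–Schwarz inequality gives $|g|\lesssim\sqrt\Delta\,H_b$ pointwise. Hence $\|g\|_n\lesssim\Delta\varepsilon$.

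Take $K=\lfloor T^{1/(2s+d)}\rfloor$. By Lemma 10, $\mathbb P(\Omega_K)\to1$. On $\Omega_K$, the bounds (3), (10) and (11) give
$$|g|_\Delta\lesssim K^{-s}+(\Delta^{-1}+K^2)\|g\|_n\lesssim(1+\Delta K^2)\varepsilon\lesssim\varepsilon.$$
Since $a$ is known and $\Delta\to0$, inequality (5) yields $\|b-b_0\|\lesssim|g|_\Delta\lesssim\varepsilon$. All bounds are uniform in $b_0$. ∎
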